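\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry,amssymb,amsthm}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\Aut{{\rm Aut}}
\def\SAut{{\rm SAut}}
\def\Out{{\rm Out}}
\def\fix{{\rm Fix}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Fixed points on acyclic manifolds]{Fixed points of $\SL(n,\Z)$ and of automorphism groups of free groups on acyclic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{20F65, 20F28, 22E40, 57S25}
\keywords{global fixed points, Zimmer programme, Smith theory, proper actions}

\begin{abstract}
The group $\SL(n,\Z)$ acts without a global fixed point on the symmetric space of $\SL(n,\R)$, a Euclidean space of dimension $\binom{n+1}2-1$. We prove that for $n\ge7$ this dimension is least possible: every action by homeomorphisms on a contractible manifold of smaller dimension has a global fixed point. The same holds for $\Z_2$-acyclic homology manifolds. We also prove that when $\SAut(F_n)$ acts on such a space of dimension less than $2^{n/6-2}$, its elementary abelian $2$-subgroups have fixed sets of the same dimensions as in a linear representation of $\SL(n,\R)$. It follows that, for large $n$, neither $\Aut(F_n)$ nor $\Out(F_n)$ acts properly on a contractible manifold of dimension less than $\binom n3$.
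\end{abstract}

\maketitle

\section{Introduction}

One measure of the rigidity of a group is the size of the smallest space on which it can act in a prescribed way. For lattices in $\SL(n,\R)$, $n\ge3$, the Zimmer programme predicts that actions on manifolds of small dimension are governed by the ambient Lie group. For smooth actions on closed manifolds this has been confirmed in the lowest dimensions \cite{BFH,BRW}. Actions by homeomorphisms, and actions on open manifolds, are well understood in dimension one \cite{DH} and much less so beyond it; see \cite{YeSurvey}.

Let $\SAut(F_n)$ be the preimage of $\SL(n,\Z)$ in the automorphism group of the free group of rank $n\ge3$. Bridson and Vogtmann \cite{BV} proved that this group, and hence $\SL(n,\Z)$, has only the trivial action on a $\Z_2$-acyclic manifold of dimension less than $n$, or on a sphere of dimension less than $n-1$. Related results appear in \cite{Par,BGV,Ye}. These theorems end at the dimension where non-trivial actions begin. Above it one cannot expect a classification up to conjugacy, since standard actions can be blown up along orbits in the manner of Denjoy \cite{CINS}. One can still ask which features of the algebraic examples are shared by all actions.

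The most basic such feature is a fixed point. Linear actions have one. The action on the symmetric space $\SL(n,\R)/{\rm SO}(n)$ does not. Bestvina and Feighn \cite{BF} proved that no lattice in $\SL(n,\R)$ acts \emph{properly} on a contractible manifold of smaller dimension than this space, and Farb \cite{Farb} found fixed points for $\SL(n,\Z)$ on CAT(0) complexes of dimension less than $n-1$. We obtain fixed points in the whole range of the Bestvina--Feighn theorem, with no geometric or smoothness hypothesis.

All actions below are by homeomorphisms. By an \emph{acyclic homology manifold} we mean a locally connected, $\Z_2$-acyclic homology manifold over $\Z_2$ (see subsection \ref{ss:hm}). Every contractible manifold without boundary is one.

\begin{theorem}\label{t:fix}
If $n\ge7$ and $d<\binom{n+1}2-1$, then every action of $\SL(n,\Z)$ on a $d$-dimensional acyclic homology manifold has a global fixed point. The global fixed set is an acyclic homology manifold, and its codimension is either a multiple of $n$ or equal to $\binom n2$.
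\end{theorem}

The symmetric space shows that the bound is sharp, and linear actions realize each of the stated codimensions. We know of no earlier proof even for smooth actions.

\begin{corollary}\label{c:least}
If $n\ge7$, the least dimension of a contractible manifold on which $\SL(n,\Z)$ can act without a global fixed point is $\binom{n+1}2-1$.
\end{corollary}

\begin{corollary}\label{c:sphere}
If $n\ge7$ and $0<d<\binom{n+1}2-1$, then $\SL(n,\Z)$ can act on $\mathbb S^{d-1}$ without a global fixed point if and only if $n$ divides $d$ or $d=\binom n2$.
\end{corollary}

The proof extends to the group $E_n(R)$ generated by the elementary matrices over any ring $R$ with identity. This includes $\SL(n,\mathbb Q)$, the discrete group $\SL(n,\R)$, and $\SL(n,\mathcal O)$ for rings of algebraic integers $\mathcal O$.

\begin{corollary}\label{c:rings}
Theorem \ref{t:fix} remains true with $E_n(R)$ in place of $\SL(n,\Z)$.
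\end{corollary}

Theorem \ref{t:fix} is false for $\SAut(F_n)$; see Remark \ref{r:affine}. But the part of its proof that compares a topological action with a linear one does extend to this group, and it holds up to exponentially large dimension. It may be viewed as a form of superrigidity for fixed sets.

\begin{theorem}\label{t:super}
Let $\SAut(F_n)$ act on an acyclic homology manifold of dimension $d<2^{n/6-2}$. There are unique integers $m_i\ge0$, for $0\le i<n/2$, such that the representation
$$L=\bigoplus_i\,(\Lambda^i\R^n)^{\oplus m_i}$$
of $\SL(n,\R)$ satisfies $\dim\fix(A)=\dim L^A$ for every elementary abelian $2$-subgroup $A\le\SAut(F_n)$.
\end{theorem}

Here $A$ acts on $L$ through $\SL(n,\Z)$. Some exponential bound is necessary, because the conclusion fails for the permutation representation on the $2^n-1$ non-zero vectors of $\Z_2^n$.

Our arguments depend on torsion and say nothing about general subgroups of finite index. We have not settled the cases $n\le6$ of Theorem \ref{t:fix}, nor whether it holds for $\Out(F_n)$.

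The last section concerns proper actions. A torsion-free subgroup of finite index in $\Out(F_n)$ has a classifying complex of dimension $2n-3$ \cite{CV}, so it acts properly on a contractible manifold of dimension $4n-6$ (see \cite{BKK}). The whole group needs far more room.

\begin{theorem}\label{t:proper}
If $n\ge121$, then neither $\Aut(F_n)$ nor $\Out(F_n)$ can act properly on an acyclic homology manifold of dimension less than $\binom n3$.
\end{theorem}

\smallskip
{\bf Sources of the method.} The use of Smith theory for the diagonal subgroup, and for the centralizers of its elements, comes from \cite{Par,BV}. Reading Borel's formula as a system of weights, permuted by a normalizer, is a classical device \cite{Hsiang}. Its linear counterpart was applied to $\Aut(F_n)$ and $\Out(F_n)$ by Potapchik and Rapinchuk \cite{PR} and by Kielak \cite{Kielak}, who also exploits the symmetries of graphs with two vertices. The decomposition used in Proposition \ref{p:refl} is a sheaf version of one due to Davis \cite{Davis}.

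\section{Linear actions and the symmetric space}\label{s:models}

We begin with three examples that explain the shape of the proof. Let $V=\R^n$, and let $D\cong\Z_2^{n-1}$ be the diagonal subgroup of $\SL(n,\Z)$. For $S\subset\{1,\dots,n\}$, let $\chi_S$ be the character of $D$ that multiplies the entries indexed by $S$. Every character has this form, and $S$ is determined up to complementation. Write $w(g)$ for the multiplicity of $-1$ as an eigenvalue of an involution $g$.

In $V^{\oplus k}$ each $\chi_{\{i\}}$ occurs $k$ times, and $\fix(g)$ has codimension $kw(g)$. In $\Lambda^2V$ each $\chi_{\{i,j\}}$ occurs once, and $\fix(g)$ has codimension $w(g)(n-w(g))$. In both cases the fixed set of $D$ is that of the whole group.

In the symmetric space, $\fix(g)$ again has codimension $w(g)(n-w(g))$. But now $\fix(D)$ is a flat of dimension $n-1$, on which the permutations of the coordinates act as a reflection group. The difference from $\Lambda^2V$ is visible on the rotation of order four in the first two coordinates. In $\Lambda^2V$ this rotation has the same fixed set as its square; in the symmetric space it does not.

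We shall see that in the range of Theorem \ref{t:fix}, the action of $D$ resembles one of these examples. The first case is quickly dealt with. In the others, the rotation of order four leads to a dichotomy: either $\fix(D)$ is fixed by the whole group, or the symmetric group acts on it by reflections. The second alternative forces $\dim\fix(D)\ge n-1$, and hence $d\ge\binom n2+n-1=\binom{n+1}2-1$.

\section{Concerning involutions in $\SL(n,\Z)$ and $\Aut(F_n)$}\label{s:inv}

\subsection{Notation}
Let $E_{ij}$ be the elementary matrices, let $r_i$ be the matrix that negates the $i$th coordinate, and let $\tau_{ij}$ be the matrix that interchanges two coordinates. Put $r_T=\prod_{i\in T}r_i$. The group of signed permutation matrices of determinant $1$ is denoted $SW$. It contains $D$ as a normal subgroup, with quotient the symmetric group $\Sigma_n$, and it generates $\SL(n,\Z)$ together with $E_{12}$. We also regard $SW$ as a subgroup of $\SAut(F_n)$, acting on a fixed basis. We write $\rho=r_1\tau_{12}$ for the rotation of order four.

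\subsection{Involutions of lattices}
An involution $g$ of a lattice $\Lambda\cong\Z^n$ is a direct sum of copies of $(1)$, $(-1)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The number $s(g)$ of summands of the last kind is the rank of $g-1$ on $\Lambda/2\Lambda$. Each summand provides an element of determinant $-1$ that commutes with $g$. Hence $w(g)$ and $s(g)$ determine the conjugacy class of an involution in $\SL(n,\Z)$.

For $2\le m\le n$, let $\Lambda_m=\{x\in\Z^n: x_1+\dots+x_m\text{ is even}\}$. The action of $D$ on $\Lambda_m$ gives, after a choice of basis, a subgroup $D^{(m)}\cong D$ of $\SL(n,\Z)$.

\begin{lemma}\label{l:lattice}
On $\Lambda_m$ we have $w(r_T)=|T|$. Moreover $s(r_T)=0$ if $T$ contains all or none of $1,\dots,m$, and $s(r_T)=1$ otherwise.
\end{lemma}

\begin{proof}
The vector $r_Tx-x$ lies in $2\Lambda_m$ exactly when $\sum_{i\in T,\,i\le m}x_i$ is even. In the first case this holds for all $x\in\Lambda_m$, and in the second it defines a subgroup of index $2$.
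\end{proof}

\subsection{A generating set for $\SL(n,\Z)$}

\begin{lemma}\label{l:gen}
Let $n\ge4$. If a subgroup $H\le\SL(n,\Z)$ contains $SW$ and the normal closure of $\rho$ in $\langle E_{12},E_{21}\rangle$, then $H=\SL(n,\Z)$.
\end{lemma}

\begin{proof}
We have $\rho E_{12}\rho^{-1}=E_{21}^{-1}$ and $\rho=E_{12}^{-1}E_{21}E_{12}^{-1}$. So $H$ contains $E_{12}^3$ and $g=E_{21}E_{12}$, which is $\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$ in the first two coordinates. It also contains the conjugate $g'=E_{32}E_{23}$, and hence the involution
$$h=(g'g)^{-1}\,\tau_{12}r_4\,(g'g).$$
A calculation shows that $h$ commutes with $r_4$, fixes the first basis vector, and has first row $(1,4,4,0,\dots,0)$. Therefore $H$ contains
$$(r_1r_4)\,h\,(r_1r_4)\,h^{-1}=E_{12}^8E_{13}^8 .$$
Multiplying this by its conjugate under $r_3r_4$ gives $E_{12}^{16}$. As $E_{12}^3\in H$, we get $E_{12}\in H$.
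\end{proof}

\subsection{Involutions of free groups}\label{ss:DS}
By a theorem of Dyer and Scott \cite{DS}, if $g\in\Aut(F_n)$ and $g^2=1$, then some basis of $F_n$ can be divided into \emph{pieces} of the following kinds:
\begin{itemize}
\item a \emph{fixed letter} $a\mapsto a$;
\item a \emph{swap} $a\leftrightarrow b$;
\item a \emph{block} of size $r\ge0$, with $x\mapsto x^{-1}$ and $y_i\mapsto x^{-1}y_ix$ for $1\le i\le r$.
\end{itemize}
We call this a \emph{normal form} for $g$, and use $\oplus$ to denote the free product of automorphisms. Fixed letters and blocks of size $0$ are called \emph{simple}. The \emph{complexity} of a normal form is the number of swaps plus the sum of the sizes of the blocks. The pieces that are not simple involve at most twice this number of letters.

Every piece provides an automorphism of determinant $-1$ that commutes with $g$: the inversion of a simple letter, a swap, or the inversion of a letter $y_i$. Hence elements of $\SAut(F_n)$ with the same normal form are conjugate in $\SAut(F_n)$. Multiplying $g$ by one of its swaps lowers the complexity by one. So does multiplying by the inversion of $y_i$, because the product inverts $x^{-1}y_i$, which can replace $y_i$ in the basis. These operations commute and can be performed simultaneously.

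If $P$ is a piece that is not simple, let $P^\flat$ be the involution of the same free factor that inverts one letter and fixes the others. On homology, $P$ and $P^\flat$ have the same trace.

\begin{lemma}\label{l:cage}
Let $P$ be a piece with $r+1$ letters that is not simple, and let $\ell\ge2$. There are homomorphisms $\theta,\theta^\flat\colon\Z_2^\ell\to\Aut(F_{2\ell-1+r})$ with the following properties.
\begin{enumerate}
\item If $u$ has $i<\ell$ non-zero coordinates, then $\theta(u)$ and $\theta^\flat(u)$ both have a normal form consisting of $i$ swaps and some fixed letters.
\item If $u=(1,\dots,1)$, then $\theta(u)$ and $\theta^\flat(u)$ have normal forms consisting of $\ell-1$ swaps together with $P$ and $P^\flat$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
Join a basepoint $o$ to a second vertex $v$ by edges $f_1,f_1',\dots,f_\ell,f'_\ell$, and let the $i$th generator of $\Z_2^\ell$ interchange $f_i$ and $f_i'$. To define $\theta^\flat$, attach $r$ fixed loops at $o$. If $P$ is a block, define $\theta$ by attaching these loops at $v$ instead. If $P$ is a swap, let $\theta$ interchange $\ell$ pairs of letters in a basis of $F_{2\ell}$, for which (1) and (2) are clear.

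In either graph, if $i<\ell$ then some edge from $o$ to $v$ is fixed, and collapsing it proves (1). The element $(1,\dots,1)$ inverts $x=f_1\bar f_1'$ and interchanges $f_j\bar f_1$ with $f_j'\bar f_1'$ for $j\ge2$. It fixes the loops at $o$. For a loop $\lambda$ at $v$, it sends $y=f_1\lambda\bar f_1$ to $x^{-1}yx$. These elements form a basis of the fundamental group, which proves (2).
\end{proof}

\section{Actions on acyclic homology manifolds}

\subsection{Homology manifolds}\label{ss:hm}
We use the definitions of \cite[\S4.1]{BV} and \cite[Chapter V]{Bredon}. An $m$-dimensional homology manifold over $\Z_2$ is a finite-dimensional, first-countable, locally compact Hausdorff space with the local $\Z_2$-homology of $\R^m$. We assume local connectedness, so that these spaces are cohomology manifolds. We write $H^*_c$ for sheaf cohomology with compact supports, with coefficients $\Z_2$ unless others are indicated.

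If $X$ is an acyclic homology manifold of dimension $m$, then Poincar\'e duality shows that $H^*_c(X)$ is a single copy of $\Z_2$ in degree $m$. Moreover $H^m_c(U)\ne0$ for every non-empty open set $U\subset X$ \cite[V.16.16]{Bredon}.

\subsection{Smith theory and Borel's formula}
We need four facts about an acyclic homology manifold $X$.
\begin{enumerate}
\item[(S1)] The fixed set of a finite $2$-group acting on $X$ is an acyclic homology manifold. In particular it is non-empty and connected. (See \cite[\S\S4.1, 4.2]{BV}, and use induction on the order of the group.)
\item[(S2)] If a closed subset $X'\ne X$ is an acyclic homology manifold, then it is nowhere dense and $\dim X'<\dim X$ \cite[V.16.19]{Bredon}.
\item[(S3)] If the fixed set of an involution has codimension $1$, then its complement has two components, and the involution interchanges them \cite[Lemma 4.11]{BV}.
\item[(S4)] If an elementary abelian $2$-group $A$ acts on $X$, then
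$$\dim X-\dim\fix(A)=\sum_{[A:B]=2}\big(\dim\fix(B)-\dim\fix(A)\big).$$
This is Borel's formula \cite[XIII, Theorem 4.3]{Borel}.
\end{enumerate}

In the setting of (S4), define the \emph{multiplicity} of a non-trivial character $\chi$ of $A$ to be $\dim\fix(\ker\chi)-\dim\fix(A)$, and that of the trivial character to be $\dim\fix(A)$. Let $T_A$ be the real representation of $A$ with these multiplicities. Applying (S4) to the action of $A/B$ on $\fix(B)$ gives
$$\dim\fix(B)=\dim T_A^B\qquad\text{for all }B\le A.$$
In particular $\dim T_A=\dim X$. If $A$ lies in a larger group acting on $X$, then its normalizer permutes the characters and preserves their multiplicities.

Write $c(g)$ for the codimension of the fixed set of $g$. A non-trivial character takes the value $-1$ on half of $A$, so
\begin{equation}\label{e:sum}
\sum_{g\in A}c(g)=\tfrac12|A|\cdot{\rm codim}\,\fix(A).
\end{equation}
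The next observation lets us determine $c$ on one conjugacy class from its values on others.

\begin{lemma}\label{l:cong}
Let $c_1,c_2$ be the codimension functions of two real representations of an elementary abelian $2$-group $A$, and let $B\le A$ have rank $j\ge1$. If $c_1$ and $c_2$ agree on $gB\smallsetminus\{g\}$, then $c_1(g)\equiv c_2(g)\pmod{2^{j-1}}$.
\end{lemma}

\begin{proof}
A character takes the value $-1$ on none, half or all of $gB$. So the sum of each $c_i$ over $gB$ is divisible by $2^{j-1}$.
\end{proof}

\begin{lemma}\label{l:mod2}
Let $k\ge3$, and let $\SL(k,\Z)$ act on an acyclic homology manifold of dimension less than $2^{k-1}-1$. If the diagonal subgroup acts trivially, then so does the whole group.
\end{lemma}

\begin{proof}
By \cite[Proposition 3.1]{BV}, the action factors through the simple group $\SL(k,\Z_2)$. In this group the $E_{1j}$ generate a subgroup $\Z_2^{k-1}$ whose normalizer is transitive on its $2^{k-1}-1$ non-trivial characters. Their common multiplicity must be $0$, so this subgroup acts trivially, and hence so does $\SL(k,\Z_2)$.
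\end{proof}

\subsection{Symmetric groups acting by reflections}

Borel's formula sees only the $2$-subgroups of $\Sigma_n$, and these do not yield the bound we need. We use the chamber structure instead.

\begin{prop}\label{p:refl}
Let $n\ge4$, and let $\Sigma_n$ act on an $m$-dimensional acyclic homology manifold $Z$. Suppose that the fixed set $H_{ij}$ of each transposition $(ij)$ has codimension $1$, and that $H_{12}\ne H_{34}$. Then $m\ge n-1$.
\end{prop}

\begin{proof}
By (S2), each transposition disjoint from $(12)$ has a fixed point outside $H_{12}$. It therefore preserves the two components of $Z\smallsetminus H_{12}$. So we can label the two sides of each $H_{ij}$ by $(i,j)$ and $(j,i)$ in a $\Sigma_n$-equivariant way. Let $s_{ij}(x)$ be $1$ on the side $(i,j)$, $-1$ on the side $(j,i)$, and $0$ on $H_{ij}$. Equivariance gives
\begin{equation}\label{e:tie}
s_{ij}(x)=0\ \Longrightarrow\ s_{ik}(x)=s_{jk}(x)\quad\text{for }k\ne i,j.
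\end{equation}

We claim that for each $x$ the relation $s_{ij}(x)\ge0$ is transitive. By \eqref{e:tie} and symmetry, it suffices to show that the open set $\Omega=\{s_{12}=s_{23}=s_{31}=1\}$ is empty. By \eqref{e:tie} again, $\Omega$ is closed in the connected set $\{s_{12}=1\}$. If it were non-empty, it would equal this set, and likewise it would equal $\{s_{23}=1\}$. Applying $(13)$, we would get $\{s_{12}=-1\}=\{s_{23}=-1\}$. Thus $H_{12}=H_{23}$, and by symmetry $H_{23}=H_{34}$, contrary to hypothesis.

So each point of $Z$ defines a total preorder on $\{1,\dots,n\}$, in which $i$ and $j$ are tied exactly when $(ij)$ fixes the point. It follows that the closed set
$$Q=\{x: s_{i,i+1}(x)\ge0\text{ for all }i<n\}$$
meets every orbit exactly once. Let $S$ be the set of transpositions $(i\ i{+}1)$, and for $x\in Q$ let $T(x)$ be the set of those that fix $x$. The stabilizer of $x$ is then $\langle T(x)\rangle$. For $T\subset S$, put $U_T=\{x\in Q:T(x)\subset T\}$; this is open in $Q$.

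Let $q\colon Z\to Q$ be the orbit map. The sheaf $q_*\Z_2$ is the subsheaf of the constant sheaf of functions $\Sigma_n\to\Z_2$ whose stalk at $x$ consists of the functions invariant under right multiplication by $\langle T(x)\rangle$. For $g\in\Sigma_n$, let $S(g)$ be the set of $\sigma\in S$ for which $g\sigma$ is shorter than $g$, and let $b_g$ be the indicator function of $g\langle S(g)\rangle$. Since $g$ is the unique longest element of this coset, the $b_g$ are linearly independent. Those with $T\subset S(g)$ are $\langle T\rangle$-invariant, and there is one for each coset of $\langle T\rangle$. They therefore form a basis of the $\langle T\rangle$-invariant functions. Thus $q_*\Z_2$ is the direct sum of the constant sheaves on the sets $U_{S(g)}$, extended by zero, and
$$H^*_c(Z)\cong\bigoplus_{g\in\Sigma_n}H^*_c(U_{S(g)}).$$
Every subset of $S$ occurs as some $S(g)$. The left side is $\Z_2$ in degree $m$. The set $U_\emptyset$ is open in $Z$, and is non-empty by (S2), so $H^m_c(U_\emptyset)\ne0$. Hence $H^*_c(U_T)=0$ for all $T\ne\emptyset$.

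For disjoint $I,T\subset S$, put $U_{I,T}=\{x\in Q: I\subset T(x)\subset I\cup T\}$. If $\sigma\notin I\cup T$, then $U_{I,T}$ is open in $U_{I,T\cup\{\sigma\}}$, with complement $U_{I\cup\{\sigma\},T}$. The associated long exact sequence shows, by induction on $|I|$, that $H^*_c(U_{I,T})=0$ whenever $T\neq\emptyset$. Taking $T=\emptyset$ in the same sequence gives
$$H^{i-1}_c(U_{I\cup\{\sigma\},\emptyset})\cong H^i_c(U_{I,\emptyset}).$$
Therefore $H_c^{m-(n-1)}(U_{S,\emptyset})\cong H^m_c(U_\emptyset)\ne0$, and $m\ge n-1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:fix}}\label{ss:fix}

Let $n\ge7$, and let $\Gamma=\SL(n,\Z)$ act on an acyclic homology manifold $X$ of dimension $d<\binom{n+1}2-1$. Put $Z=\fix(D)$ and $m=\dim Z$. We shall prove that $\Gamma$ fixes $Z$ pointwise.

The multiplicity of $\chi_S$ depends only on $|S|$, since $SW$ normalizes $D$. For $3\le i\le n/2$, the number of characters $\chi_S$ with $|S|=i$ is $\binom ni$, or $\frac12\binom ni$ if $2i=n$. As $n\ge7$, this number is at least $\binom{n+1}2-1$, so these characters do not occur. Since $d\le\binom n2+n-2$, there are two possibilities for the non-trivial characters that do occur.
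\begin{enumerate}
\item[(I)] They are the $\chi_{\{i\}}$, each with the same multiplicity $k\ge0$. Then $d=m+kn$ and $c(r_T)=k|T|$.
\item[(II)] They are the $\chi_{\{i,j\}}$, each with multiplicity $1$. Then $d=m+\binom n2$, $m\le n-2$ and $c(r_T)=|T|(n-|T|)$.
\end{enumerate}
The same dichotomy applies to $D^{(n)}$, because $SW$ preserves $\Lambda_n$. In view of (S1), the assertions about the fixed set will follow once we know that it equals $Z$.

\medskip
\emph{Case} (I). Let $T$ be a set of $n$ or $n-1$ indices, whichever number is even. Let $\Gamma_T\cong\SL(|T|,\Z)$ be the subgroup supported on these coordinates, and put $D_T=D\cap\Gamma_T$. The fixed sets of $D_T$ and of its element $r_T$ both have codimension $k|T|$, so they coincide by (S2). Since $r_T$ is central in $\Gamma_T$, this group acts on $\fix(r_T)$, and $D_T$ acts trivially there. We have $d<2^{n-2}-1$, so Lemma \ref{l:mod2} shows that $\Gamma_T$ fixes $\fix(r_T)\supset Z$ pointwise. The subgroups $\Gamma_T$ generate $\Gamma$, so we are done.

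\medskip
\emph{Case} (II). We first extend the formula for $c$ beyond $D$.

\begin{lemma}\label{l:s1}
In Case {\rm(II)}, let $A\le\Gamma$ be an elementary abelian $2$-group with $s(g)\le1$ for all $g\in A$. Then $\dim\fix(A)=m+\dim(\Lambda^2V)^A$.
\end{lemma}

\begin{proof}
By \eqref{e:sum} it suffices to prove that $c(g)=w(g)(n-w(g))$ when $s(g)\le1$. If $s(g)=0$, then $g$ is conjugate into $D$. If $s(g)=1$, then $g$ is conjugate into $D^{(n)}$, by Lemma \ref{l:lattice}. So we need only exclude alternative (I) for $D^{(n)}$.

Suppose then that $c(g)=kw(g)$ whenever $s(g)=1$, where $kn\le d$ and hence $k<n-2$. Consider the subgroup $B=\{r_T:1\notin T\}$ of $D^{(n-2)}$, which has rank $n-2$. By Lemma \ref{l:lattice}, its only non-trivial element with $s=0$ is $g=r_{n-1}r_n$. So on $B\smallsetminus\{g\}$ the function $c$ agrees with the codimension function of $V^{\oplus k}$, while $c(g)=2(n-2)$. By Lemma \ref{l:cong}, $2^{n-3}$ divides $2(n-2)-2k$. This is impossible, because $0<2(n-2)-2k<2^{n-3}$.
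\end{proof}

Let $D_0\le D$ consist of the matrices whose first and second entries agree and whose third and fourth entries agree. Put $Y=\fix(D_0)$ and
$$a=r_1r_5,\qquad t=\tau_{12}r_5,\qquad a'=r_3r_5,\qquad t'=\tau_{34}r_5.$$
These four involutions centralize $D_0$, and they commute modulo $D_0$. So they generate an elementary abelian group of homeomorphisms of $Y$. We write $g\equiv h$ if $g$ and $h$ agree on $Y$. The permutation $(13)(24)$ preserves $Y$ and interchanges $(a,t)$ with $(a',t')$.

The group $D_0$ has two eigenspaces of dimension $2$ in $V$, and its other eigenspaces are lines. Adjoining $a$ or $t$ splits the first plane into lines, and adjoining $a'$ or $t'$ splits the second. Lemma \ref{l:s1} therefore shows that $\dim Y=m+2$ and that each of $a,t,a',t'$ has a fixed set of codimension $1$ in $Y$. It also shows that the pairs $\{a,a'\}$, $\{t,a'\}$ and $\{a,t'\}$ have fixed sets of codimension $2$ in $Y$. For the first pair this fixed set is $Z$. In particular,
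\begin{equation}\label{e:distinct}
a\not\equiv a',\qquad t\not\equiv a',\qquad t'\not\equiv a.
\end{equation}
In the representation that (S4) associates to the action on $Y$, each of the four involutions negates exactly one line of a fixed decomposition into characters. Two of them agree on $Y$ if and only if they negate the same line. Thus $t$ acts trivially on $Z$ if $t\equiv a$, and otherwise its fixed set has codimension $1$ in $Z$.

We claim that $t\equiv a$. Suppose not; then also $t'\not\equiv a'$.

If $t\not\equiv t'$, the four lines are distinct. Then $t$ and $t'$ have distinct fixed sets of codimension $1$ in $Z$. They represent $(12)$ and $(34)$ in the action of $SW/D=\Sigma_n$ on $Z$. Proposition \ref{p:refl} gives $m\ge n-1$, contrary to (II).

If $t\equiv t'$, embed $\GL(2,\Z)$ in $\Gamma$ using the first two coordinates, multiplying the matrices of determinant $-1$ by $r_5$. The image $G$ centralizes $D_0$ and $t'$. Hence all $G$-conjugates of $t$ act on $Y$ as $t$ does. Now $r_1E_{12}$ is conjugate to $\tau_{12}$ in $\GL(2,\Z)$, so $E_{12}\equiv at$. In particular $E_{12}$ preserves $Z$. So does $SW$, and therefore so does $\Gamma$. By Lemma \ref{l:mod2}, $\Gamma$ acts trivially on $Z$. But $t$ does not, by \eqref{e:distinct} and our supposition. This contradiction proves the claim.

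It follows that $t$ fixes $Z$ pointwise, and hence so does $SW$. It also follows that $\rho=at$ acts trivially on $Y$. The group $\langle E_{12},E_{21}\rangle$ preserves $Y$, so the normal closure of $\rho$ in this group fixes $Y\supset Z$ pointwise. By Lemma \ref{l:gen}, $\Gamma$ fixes $Z$ pointwise. \qed

\subsection{Proof of the corollaries}
Corollary \ref{c:least} follows from the theorem and the example of the symmetric space. (If the manifold has boundary, apply the theorem to its interior.)

For Corollary \ref{c:sphere}, extend an action on $\mathbb S^{d-1}$ radially to $\R^d$. There is no fixed point on the sphere exactly when the fixed set in $\R^d$ is the origin, that is, when it has codimension $d$. Conversely, there is no fixed ray in $V^{\oplus k}$ or in $\Lambda^2V$.

For Corollary \ref{c:rings}, pull the action back along $\SL(n,\Z)\to E_n(R)$ and keep the notation of subsection \ref{ss:fix}. We show that every elementary matrix $E_{ij}(x)$, $x\in R$, fixes $Z$ pointwise. In Case (I), choose $T$ containing distinct indices $i,j,l$. The matrix $E_{il}(x)$ preserves $\fix(r_T)$, and $E_{lj}(1)$ fixes this set pointwise. So their commutator $E_{ij}(x)$ fixes it pointwise. In Case (II), $E_{12}(x)$ preserves $Y$ and $\rho$ acts trivially on $Y$. Hence their commutator $g=E_{12}(x)E_{21}(x)$ fixes $Z$ pointwise. So does $gE_{23}(1)g^{-1}E_{23}(-1)=E_{13}(x)$, and we finish by conjugating with $SW$. \qed

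\subsection{Proof of Theorem \ref{t:super}}

We may assume that $d\ge1$. Put $\ell=\lceil n/6\rceil$, so that
$$\ell\ge3,\qquad d<2^{\ell-2},\qquad n\ge6\ell-5.$$
As before, the multiplicity of a character $\chi_S$ of $D\le\SAut(F_n)$ depends only on $|S|$. Characters with $|S|=n/2$ are too numerous to occur. Let $m_i$ be the multiplicity when $|S|=i<n/2$. This is the only choice for which $L$ can have the required property on the subgroups of $D$. With this choice $\dim L=d$, and the codimension function $c_L$ of $L$ agrees with $c$ on $D$.

By \eqref{e:sum}, it suffices to prove that $c(g)=c_L(g)$ for every involution $g\in\SAut(F_n)$. Note that $c_L(g)$ depends only on the trace of $g$ on homology.

We use Lemma \ref{l:cong} in the following form. Given commuting elements $b_1,\dots,b_\ell$, write $b_I=\prod_{i\in I}b_i$.

\begin{enumerate}
\item[($*$)] \emph{Let $g,b_1,\dots,b_\ell$ and $g',b_1',\dots,b_\ell'$ be two lists of commuting elements of order at most $2$ in $\Aut(F_n)$, with $\det g=\det g'=1$ and $\det b_i=\det b_i'$. If $c(gb_I)=c(g'b_I')$ for all $I\ne\emptyset$ with $\det b_I=1$, then $c(g)=c(g')$. Likewise, if $c(gb_I)=c_L(gb_I)$ for all such $I$, then $c(g)=c_L(g)$.}
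\end{enumerate}

To see this, regard the lists as homomorphisms from $\Z_2\times\Z_2^\ell$ and restrict them to the kernel of the determinant. This kernel meets $\Z_2^\ell$ in a subgroup of rank at least $\ell-1$. So the two values in question are congruent modulo $2^{\ell-2}$, and both lie between $0$ and $d$.

\begin{lemma}\label{l:flat}
Let $P\oplus h\in\SAut(F_n)$ be in normal form, where $P$ is a piece that is not simple. Suppose that $P$ and the blocks of positive size in $h$ together involve at most $2\ell-2$ letters. Then $c(P\oplus h)=c(P^\flat\oplus h)$.
\end{lemma}

\begin{proof}
We use downward induction on the number of swaps in $h$.

Suppose that there are at least $\ell-1$, and remove $\ell-1$ of them from $h$ to obtain $h_0$. Take $\theta,\theta^\flat$ from Lemma \ref{l:cage}. Let $g=\theta(1,\dots,1)\oplus h_0$, and let the $b_i$ be the images under $\theta$ of the standard generators, extended by the identity. Define $g'$ and $b_i'$ in the same way using $\theta^\flat$. For $I\ne\emptyset$, the elements $gb_I$ and $g'b'_I$ have the same normal form, so they are conjugate in $\SAut(F_n)$ when they lie in it. By ($*$), $c(g)=c(g')$. These two elements have the normal forms $P\oplus h$ and $P^\flat\oplus h$.

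Now suppose that $h$ has at most $\ell-2$ swaps. The number of its simple letters is at least
$$n-(2\ell-2)-(2\ell-4)\ \ge\ 2\ell+1.$$
So we can choose $\ell$ disjoint pairs of simple letters, each pair consisting either of two fixed letters or of two inverted letters. Let $b_i$ interchange the letters of the $i$th pair. Then $b_i$ commutes with $h$, and $hb_I$ has a normal form with $|I|$ more swaps than $h$ and the same blocks of positive size. By induction, $c(P\oplus hb_I)=c(P^\flat\oplus hb_I)$ for all $I\ne\emptyset$ with $\det b_I=1$. Another application of ($*$) completes the proof.
\end{proof}

We now prove that $c(g)=c_L(g)$ by induction on the complexity of a normal form for $g$. If the complexity is $0$, then $g$ is conjugate into $D$.

If the complexity is positive and less than $\ell$, write $g=P\oplus h$ with $P$ not simple. Then $P^\flat\oplus h$ has smaller complexity and the same trace. By Lemma \ref{l:flat},
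$$c(g)=c(P^\flat\oplus h)=c_L(P^\flat\oplus h)=c_L(g).$$

If the complexity is at least $\ell$, choose $b_1,\dots,b_\ell$ from among the swaps of $g$ and the inversions of the letters $y_i$ in its blocks. As we saw in subsection \ref{ss:DS}, $gb_I$ has a normal form of smaller complexity whenever $I\ne\emptyset$. The second part of ($*$) gives $c(g)=c_L(g)$. \qed

\begin{remark}
Every involution of $\SL(n,\Z)$ is conjugate into $SW$, and so lifts to an involution of $\SAut(F_n)$. By \eqref{e:sum}, Theorem \ref{t:super} therefore holds for actions of $\SL(n,\Z)$ and all of its elementary abelian $2$-subgroups, including those that do not lift.
\end{remark}

\begin{remark}\label{r:affine}
Satoh \cite{Satoh} proved that $H^1(\Aut(F_n);H_1(F_n;\Z))\cong\Z$. A generator defines an affine action on $\R^n$ with no global fixed point, and the class remains non-zero over $\R$ on every subgroup of finite index. Together with \cite{BV}, this shows that the number in Corollary \ref{c:least} becomes $n$ when $\SL(n,\Z)$ is replaced by $\SAut(F_n)$.
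\end{remark}

\section{Proper actions of $\Aut(F_n)$ and $\Out(F_n)$}

Let $a,x,y,z_1,\dots,z_{n-3}$ be a basis of $F_n$. In the formulas below, letters that are not mentioned are fixed. Define
$$\kappa\colon\ x\mapsto axa^{-1},\quad y\mapsto a^{-1}ya.$$
Every power of $\kappa$ fixes $a$ and $z_1$, so $\kappa$ has infinite order in $\Out(F_n)$. Theorem \ref{t:proper} is therefore a consequence of the following statement.

\begin{prop}\label{p:kappa}
If $n\ge121$, then $\kappa$ has a fixed point in every action of $\SAut(F_n)$ on an acyclic homology manifold of dimension less than $\binom n3$.
\end{prop}

\begin{proof}
For $n\ge121$ we have $\binom n3<2^{n/6-2}$, so Theorem \ref{t:super} applies. The bound on the dimension gives $m_i=0$ for $i\ge3$.

Write $e_u$ for the inversion of a letter $u$, and define involutions
\begin{align*}
\omega&\colon\ a\mapsto a^{-1},\quad x\mapsto y,\quad y\mapsto x,\\
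\sigma&\colon\ a\mapsto a^{-1},\quad x\mapsto axa^{-1},\quad y\mapsto a^{-1}ya.
\end{align*}
Let $C\le\SAut(F_n)$ be the elementary abelian group generated by $\omega$, $e_xe_y$ and the products $e_{z_i}e_{z_j}$. Both $e_a$ and $\sigma$ centralize $C$. So
$$A=\langle C,\,e_ae_{z_1}\rangle\qquad\text{and}\qquad A'=\langle C,\,\sigma e_{z_1}\rangle$$
are elementary abelian subgroups of $\SAut(F_n)$.

They have the same image in $\SL(n,\R)$, namely the group of all sign changes of determinant $1$ in the basis $a,\ x+y,\ x-y,\ z_1,\dots,z_{n-3}$. The image of $C$ is the kernel of the character that multiplies the first three signs. This character does not occur in $\Lambda^iV$ for $i\le2$. Hence $L^A=L^C=L^{A'}$. By Theorem \ref{t:super} and (S2),
$$\fix(A)=\fix(C)=\fix(A').$$
This set is non-empty by (S1), and it is fixed pointwise by $(e_ae_{z_1})(\sigma e_{z_1})=\kappa^{\pm1}$.
\end{proof}

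\begin{remark}
The bound in Proposition \ref{p:kappa} is best possible to within a factor that tends to $3$. Indeed, twice the Johnson homomorphism extends to a crossed homomorphism on $\Aut(F_n)$ \cite{Kaw}. This gives an affine action on a space of dimension $n\binom n2$ in which $\kappa$ is a non-zero translation. That action is not proper, and we do not know whether $\Out(F_n)$ acts properly on a contractible manifold of dimension $O(n^3)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BF} M.~Bestvina and M.~Feighn, \emph{Proper actions of lattices on contractible manifolds}, Invent. Math. 150 (2002), 237--256.

\bibitem{BKK} M.~Bestvina, M.~Kapovich and B.~Kleiner, \emph{Van Kampen's embedding obstruction for discrete groups}, Invent. Math. 150 (2002), 219--235.

\bibitem{Borel} A.~Borel, \emph{Seminar on transformation groups}, Ann. of Math. Studies 46, Princeton, 1960.

\bibitem{Bredon} G.~E.~Bredon, \emph{Sheaf theory}, 2nd ed., Springer, 1997.

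\bibitem{BGV} M.~R.~Bridson, F.~Grunewald and K.~Vogtmann, \emph{Actions of arithmetic groups on homology spheres and acyclic homology manifolds}, arXiv:1207.3069.

\bibitem{BV} M.~R.~Bridson and K.~Vogtmann, \emph{Actions of automorphism groups of free groups on homology spheres and acyclic manifolds}, Comment. Math. Helv. 86 (2011), 73--90; arXiv:0803.2062.

\bibitem{BFH} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's conjecture for actions of $\SL(m,\Z)$}, Invent. Math. 221 (2020), 1001--1060.

\bibitem{BRW} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, \emph{Boundary actions by higher-rank lattices: classification and embedding in low dimensions, local rigidity, smooth factors}, arXiv:2405.16202.

\bibitem{CINS} C.~Connell, M.~Islam, T.~Nguyen and R.~Spatzier, \emph{Boundary actions of lattices and $C^0$ local semi-rigidity}, arXiv:2303.00543.

\bibitem{CV} M.~Culler and K.~Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986), 91--119.

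\bibitem{Davis} M.~W.~Davis, \emph{The homology of a space on which a reflection group acts}, Duke Math. J. 55 (1987), 97--104.

\bibitem{DH} B.~Deroin and S.~Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

\bibitem{DS} J.~L.~Dyer and G.~P.~Scott, \emph{Periodic automorphisms of free groups}, Comm. Algebra 3 (1975), 195--201.

\bibitem{Farb} B.~Farb, \emph{Group actions and Helly's theorem}, Adv. Math. 222 (2009), 1574--1588.

\bibitem{Hsiang} W.-Y.~Hsiang, \emph{Cohomology theory of topological transformation groups}, Springer, 1975.

\bibitem{Kaw} N.~Kawazumi, \emph{Cohomological aspects of Magnus expansions}, arXiv:math/0505497.

\bibitem{Kielak} D.~Kielak, \emph{Outer automorphism groups of free groups: linear and free representations}, J. Lond. Math. Soc. 87 (2013), 917--942.

\bibitem{Par} K.~Parwani, \emph{Actions of $\SL(n,\Z)$ on homology spheres}, arXiv:math/0504189.

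\bibitem{PR} A.~Potapchik and A.~Rapinchuk, \emph{Low-dimensional linear representations of $\Aut\,F_n$, $n\ge3$}, Trans. Amer. Math. Soc. 352 (2000), 1437--1451.

\bibitem{Satoh} T.~Satoh, \emph{Twisted first homology groups of the automorphism group of a free group}, J. Pure Appl. Algebra 204 (2006), 334--348.

\bibitem{Ye} S.~Ye, \emph{Low-dimensional representations of matrix groups and group actions on CAT(0) spaces and manifolds}, arXiv:1207.6747.

\bibitem{YeSurvey} S.~Ye, \emph{A survey of topological Zimmer's program}, arXiv:2002.01206.

\end{thebibliography}

\end{document}
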